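# Lattice polymers adsorb at every attractive penetrable surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that self-avoiding walks, lattice trees and lattice animals on $\mathbb Z^d$, $d\ge2$, are adsorbed by a penetrable hyperplane however weak the attraction. The proof rests on two new size estimates. An $n$-step self-avoiding walk stays within distance $n/(\log n)^{c}$ of its starting point with overwhelming probability; the best previous bound valid in all dimensions was $n/\exp(c\log^*n)$. A uniform lattice tree or animal of size $n$ has diameter at most $n\exp(-c(\log\log n)^2)$ with overwhelming probability.

## 1. Introduction

Fix $d\ge2$. We consider four models of a polymer of size $n$ in $\mathbb Z^d$:

- self-avoiding walks with $n$ steps;
- lattice trees with $n$ bonds (equivalently, $n+1$ sites);
- bond animals, that is, connected subgraphs with $n$ bonds;
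- site animals, that is, connected sets of $n$ sites.

The last three are the *branched* models. Let $a_n$ count polymers of size $n$ up to translation. The growth constant $\lambda=\lim a_n^{1/n}$ exists by standard concatenation arguments [12, 16]. For walks we also write $c_n$ and $\mu$.

Let $\kappa(\omega)$ be the number of sites of $\omega$ in the hyperplane $\{x_1=0\}$, which the polymer may cross. Put

$$Z_n(\beta)=\sum_\omega e^{\beta\kappa(\omega)},\qquad F(\beta)=\liminf_{n\to\infty}\frac1n\log Z_n(\beta).$$

The sum is over polymers of size $n$ that contain the origin (for walks, that start there). For walks the lower limit is a limit [5].

For $\beta\le0$ we have $F(\beta)=\log\lambda$. For walks see [5]. In the branched models, extending a polymer by one step below its lowest site gives $Z_{n+1}(\beta)\ge e^\beta a_n$. The adsorption point is

$$\beta_c^P=\sup\{\beta:F(\beta)=\log\lambda\}.$$

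### Previous results

Hammersley, Torrie and Whittington [5] proved for walks that $\beta_c^P$ is nonnegative and strictly below the adsorption point of an impenetrable surface. Janse van Rensburg and You [10] did the same for trees. It has long been conjectured that $\beta_c^P=0$. Madras [15] proved this conditionally. His hypothesis is that at least an inverse-polynomial fraction of trees, or of self-avoiding bridges, have span at most $n/\log^2n$.

The known size estimates in low dimensions fall far short of this hypothesis.

- Duminil-Copin and Hammond [4] proved that self-avoiding walk has displacement $o(n)$.
- Arikök, Panagiotis, Pischke and Powell [2] recently improved this to $n/\exp(c\log^*n)$. They bound the probability of reaching distance $n/\rho$ by $e^{-n/T}$, where $T$ is a tower of exponentials of height $O(\log\rho)$.
- For lattice trees, the growth of the diameter is a problem of Schramm [18, Problem 2.8]. I know of no earlier $o(n)$ bound for trees or animals in low dimensions.

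Much sharper estimates hold in high dimensions, by the lace expansion [7, 8]. On the honeycomb lattice, Krachun and Panagiotis [13] proved the bound $O(n/\log n)$, and the preprint [17] announces the exponent $3/4$. Those results are specific to that lattice.

### New results

**Theorem A (adsorption).** *In each of the four models and every dimension $d\ge2$, we have $F(\beta)>\log\lambda$ for all $\beta>0$. Thus $\beta_c^P=0$.*

This follows from an estimate on the cost of confinement. Let $a_n(L)$ count, up to translation, the polymers of size $n$ whose sites meet at most $L$ of the layers $\{x_1=j\}$. Let $\lambda_L=\lim a_n(L)^{1/n}$. This limit exists by submultiplicativity for walks, and by Lemma 3 below otherwise.

**Theorem B (confinement).** *In all four models,*

$$\liminf_{L\to\infty}L\log(\lambda/\lambda_L)=0.$$

*In the branched models, $L\log(\lambda/\lambda_L)=O((\log L)^{-M})$ for every $M$.*

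The main work lies in the next two theorems.

**Theorem C (walks).** *There is $\rho_0=\rho_0(d)$ such that, for $\rho\ge\rho_0$ and $n\ge\exp(\rho^{3000})$, the number of $n$-step self-avoiding walks $\gamma$ from the origin with $\max_i\|\gamma_i\|_\infty\ge n/\rho$ is at most*

$$\mu^n\exp\big(-n\,e^{-\rho^{3000}}\big).$$

*In particular, since $c_n\ge\mu^n$, a uniform walk satisfies, for large $n$,*

$$\mathbb P\Big(\max_i\|\gamma_i\|_\infty\ge \frac{n}{(\log n)^{1/6000}}\Big)\le\exp\big(-n\,e^{-\sqrt{\log n}}\big).$$

**Theorem D (branched polymers).** *In each branched model, for every $\varepsilon>0$ and all large $n$, the proportion of polymers of size $n$ with diameter at least*

$$n\exp\big(-\tfrac1{40}(\log\log n)^2\big)$$

*is at most $\exp(-n^{1-\varepsilon})$. This holds even for the intrinsic diameter.*

Theorem C replaces the tower in [2] by a single exponential of a power of $\rho$. Its proof uses no result of [2] or [4], so it also gives a short new proof of sub-ballisticity. Theorem D verifies Madras's hypothesis for trees. Theorem C does not verify it for walks, but Section 4 gives a sharper criterion, for which a displacement $o(n/\log\log n)$ is enough.

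**Scope.** The conjectured size bounds $n^{\nu+o(1)}$ with $\nu<1$ remain open. We also make no claim about bond animals counted by their number of *sites*, which is the convention for animals in [15]. In that model the pieces of a cut animal do not determine the bonds running between them.

**Ideas and credit.** In both size estimates, a pigeonhole argument shows that a very long polymer is geometrically simple over a wide range of scales. This is related to the use of straight runs by Aizenman and Burchard [1]. Such a polymer can be cut in many places, and the cuts can afterwards be located cheaply.

For walks, we combine the zigzag unfolding of [4, 6] with a bend, in the spirit of the stick-breaking of [4]. The new point is that each bend can be recovered as an extremum of a second linear functional. For branched polymers, we locate the cuts by a random search and compare with Madras's bound [14] on $a_n$. The passage from small span to adsorption follows the idea of [15].

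Constants $c,C>0$ depend only on $d$ and the model.

## 2. Self-avoiding walks: proof of Theorem C

All walks in this section are self-avoiding. The *weight* of a set of walks from the origin is the sum of $\mu^{-|\gamma|}$ over the set, where $|\gamma|$ is the number of steps. Our only input is the Hammersley–Welsh bound [6]:

$$c_n\mu^{-n}\le e^{C_0\sqrt n}.\tag{1}$$

A *frame* is one of the eight pairs of linear functionals

$$(f,g)=(\pm x_1,\pm x_2)\quad\text{or}\quad\big(\pm(x_1+x_2),\pm(x_1-x_2)\big).$$

Along any step, $f$ and $g$ change by at most $1$. There is a unit step $\mathbf e$ with $f(\mathbf e)=1$. There is also a lattice reflection $\sigma$ with $f\circ\sigma=f$ and $g\circ\sigma=-g$: either negate $x_2$, or exchange $x_1$ and $x_2$.

Given a frame, a time interval $[p,q]$ is a *gate* of $\gamma$ if

$$f(\gamma_i)<f(\gamma_j)\quad\text{and}\quad g(\gamma_i)<g(\gamma_j)\qquad\text{for all }i\le p,\ j\ge q.$$

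### 2.1 Walks with many gates are rare

**Lemma 1.** *Let $b$ be a sufficiently large integer, let $t\ge b^7$, and fix a frame. Let $\mathcal E$ be the set of $t$-step walks that have times $\tau_0<\dots<\tau_K$, with $K\ge t/b$, such that every $[\tau_{a-1},\tau_a]$ is a gate. Then $\mathcal E$ has weight at most $\exp(2C_0\sqrt t-t/b^6)$.*

*Proof.* Fix such times for each $\gamma\in\mathcal E$. Put $s=b^4$ and $k=\lceil t/b^6\rceil$.

**Windows.** Call the intervals $[\tau_{4m},\tau_{4m+4}]$ *windows*. There are at least $t/(5b)$ of them, with disjoint interiors. Hence at least $t/(10b)$ are *short*, meaning of length at most $10b$.

A *selection* is a set of $k$ short windows at mutual distances greater than $s$. Windows have length at least $4$, so choosing one excludes at most $s$ windows. Since $ks\le t/(20b)$, each $\gamma\in\mathcal E$ has at least

$$\frac1{k!}\Big(\frac t{20b}\Big)^k\tag{2}$$

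selections.

**A zigzag in each window.** Write $y_u=f(\gamma_u)$ and consider the window $[\tau_{4m},\tau_{4m+4}]$. Let $z$ be the last time with $y_z\le y_{\tau_{4m+2}}$. Let $i$ be the first maximizer of $y$ on $[0,z]$, and let $j$ be the first minimizer of $y$ on $[i,z]$. The two middle gates give

$$\tau_{4m+1}<i\le j\le z<\tau_{4m+3}.$$

By construction,

$$y_u\le y_i\ \text{ for }u\le j,\qquad y_u\ge y_j\ \text{ for }u\ge i.\tag{3}$$

The two outer gates give

$$g(\gamma_u)<g(\gamma_i)\ \text{ for }u\le\tau_{4m},\qquad g(\gamma_u)>g(\gamma_j)\ \text{ for }u\ge\tau_{4m+4}.\tag{4}$$

**Surgery.** Take a selection $W_1,\dots,W_k$, in increasing order, with zigzags $(i_r,j_r)$. Cut $\gamma$ at these times into

$$P_0,\ R_1,\ P_1,\ \dots,\ R_k,\ P_k,\qquad R_r=\gamma[i_r,j_r].$$

A piece $R_r$ may have no steps. Replace each $R_r$ by its image under $x\mapsto-x$. Replace $P_r$ by $\sigma P_r$ when $r$ is odd. Concatenate the resulting pieces in order, inserting one step $\mathbf e$ between consecutive pieces. Call the result $\gamma'$. It has $t+2k$ steps.

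By (3), every transformed piece except the last ends at a maximum of $f$ on that piece. Every transformed piece except the first starts at a minimum. The inserted steps therefore make the ranges of $f$ on the pieces disjoint, so $\gamma'$ is self-avoiding.

**Recovering the cuts.** Write $G_u=g(\gamma'_u)$. Call $u$ a *peak* if it is the first maximizer of $G$ on $[u-s,u+s]\cap[0,t+2k]$. Define *troughs* in the same way using minima. Distinct peaks are more than $s$ apart, as are distinct troughs. So there are at most $4t/s$ peaks and troughs in total.

Let $W_r'$ be the time interval of $\gamma'$ that corresponds to $W_r$. It has length at most $10b+2$ and contains two inserted steps. Times at most $s$ before $W'_r$ belong to the image of $P_{r-1}$. Times at most $s$ after it belong to the image of $P_r$.

Suppose $r$ is odd, so that $P_r$ is reflected and $P_{r-1}$ is not. By (4), the value of $G$ at each of these outside times is strictly less than $\max_{W'_r}G$. Thus the first maximizer of $G$ on $W_r'$ is a peak. If $r$ is even, $W'_r$ contains a trough for the same reason.

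Given $\gamma'$, there are at most $(4t/s)^k/k!$ possibilities for these $k$ extrema. Given the extrema, there are at most $(25b)^{2k}$ possibilities for the positions of the inserted steps. Those positions determine $\gamma$ and the selection. Comparing with (2),

$$|\mathcal E|\le c_{t+2k}\Big(\frac{4t}{s}\cdot(25b)^2\cdot\frac{20b}t\Big)^k=c_{t+2k}\Big(\frac{50000}b\Big)^k.$$

For $b\ge50000\,e\mu^2$, the lemma follows from (1). ∎

### 2.2 Straight walks are rare

Write $\bar\gamma$ for the projection of $\gamma$ to the first two coordinates, and $|\cdot|$ for the Euclidean norm of a vector. Let $w$ be an integer and $t=w^{60}$. For a $t$-step walk put

$$X=|\bar\gamma_t-\bar\gamma_0|,\qquad \xi_j=\bar\gamma_{jw}-\bar\gamma_{(j-1)w}\quad(1\le j\le t/w).$$

Call the walk *straight* if

$$X\ge t/w\qquad\text{and}\qquad\sum_j|\xi_j|\le\big(1+\tfrac1{144}\big)X.\tag{5}$$

**Lemma 2.** *For large $w$, the straight walks have weight at most $\exp(-t^{3/4})$.*

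*Proof.* Let $\gamma$ be straight and put $v=(\bar\gamma_t-\bar\gamma_0)/X$. Let $p\ge q$ be the absolute values of the two coordinates of $v$. With suitable signs, the two kinds of frame give $\min(f(v),g(v))=q$ and $p-q$ respectively. Since $p\ge1/\sqrt2>2/3$, some frame has $f(v),g(v)\ge1/3$.

For this frame and any unit vector $u\in\mathbb R^2$,

$$\min(f(u),g(u))\ge\tfrac13-\sqrt2\,|u-v|=\tfrac13-2\sqrt{1-u\cdot v}\ge\tfrac16-6(1-u\cdot v).$$

Put $m_j=\min(f(\xi_j),g(\xi_j))$ and $\eta_j=|\xi_j|-v\cdot\xi_j\ge0$. Then $m_j\ge|\xi_j|/6-6\eta_j$. By (5), $\sum\eta_j\le X/144$. Hence

$$\sum_jm_j\ge X/8,\qquad\sum_j\max(-m_j,0)\le X/24.$$

Consider the partial sums $S_j=m_1+\dots+m_j$. The levels in $(0,X/8)$ that this sequence never equals and never crosses downward have measure at least $X/12$. Each such level is crossed exactly once. By averaging, some arithmetic progression of spacing $3w$ contains at least $X/(36w)$ of them. Call these $\ell_0<\dots<\ell_K$. For large $w$ we have $K\ge t/(40w^2)$.

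Let $j_a$ be the first index with $S_{j_a}>\ell_a$, and put $\tau_a=wj_a$. These times are strictly increasing, because $|m_j|\le w$.

Suppose $i\le\tau_{a-1}$ and $i'\ge\tau_a$. Choose $j<j_{a-1}$ and $j'\ge j_a$ with $|i-jw|\le w$ and $|i'-j'w|\le w$. Then

$$f(\gamma_{i'})-f(\gamma_i)\ge S_{j'}-S_j-2w>\ell_a-\ell_{a-1}-2w>0.$$

The same holds for $g$. So every $[\tau_{a-1},\tau_a]$ is a gate.

Apply Lemma 1 with $b=40w^2$ to each of the eight frames. The weight of the straight walks is at most $8\exp(2C_0\sqrt t-40^{-6}t^{4/5})$, which is enough. ∎

### 2.3 Choosing the scale

Let $\rho$ be large and $n\ge\exp(\rho^{3000})$. At the cost of a factor $d$, we may count only walks with $\max_i|x_1(\gamma_i)|\ge n/\rho$. Put

$$w_0=\lceil8\rho\rceil,\qquad w_{j+1}=w_j^{60},\qquad J=\lceil601\log(2\rho)\rceil.$$

Since $601\log60<2462$, we have $w_J\le\exp(\rho^{2500})$.

Let $n'$ be the largest multiple of $w_J$ not exceeding $n$, and define

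$$D_j=\sum_{i=1}^{n'/w_j}\big|\bar\gamma_{iw_j}-\bar\gamma_{(i-1)w_j}\big|.$$

By the triangle inequality,

$$n\ge D_0\ge\dots\ge D_J\ge n/\rho-w_J\ge n/(2\rho).$$

Since $(1+\frac1{600})^J>2\rho$, some $j<J$ satisfies $D_j\le(1+\frac1{600})D_{j+1}$. Put $w=w_j$ and $t=w_{j+1}$.

Divide the first $n'$ steps into blocks of $t$ steps. The displacements $X$ of the blocks sum to $D_{j+1}$.

- Blocks violating the first condition of (5) contribute at most $n/w\le D_{j+1}/4$.
- Blocks violating the second contribute at most $144(D_j-D_{j+1})\le D_{j+1}/4$.

The straight blocks therefore contribute at least $n/(4\rho)$, so there are at least $n/(4\rho t)$ of them.

Now sum over the set of straight blocks, ignoring avoidance between blocks. Use Lemma 2 for straight blocks, and (1) for the other blocks and for the last $n-n'$ steps. The weight associated with a given $j$ is at most

$$e^{C_0\sqrt{w_J}}\big(2e^{C_0\sqrt t}\big)^{n/t}\exp\Big(-\frac{n}{4\rho\,t^{1/4}}\Big)\le\exp\Big(-\frac n{8\rho\,w_J}\Big).$$

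The last inequality uses $\rho^{60}\le t\le w_J$ and $n\ge w_J^3$. Multiplying by $dJ$ gives at most $\exp(-ne^{-\rho^{3000}})$. This proves Theorem C. ∎

## 3. Branched polymers: proof of Theorem D

A *cell* is a site for site animals, and a bond in the other two models. Sites are adjacent if they are neighbours. Bonds are adjacent if they share an endpoint. The graph of cells has degree at most $\Delta=4d$.

A polymer $A$ is a finite connected set of $|A|$ cells, containing no lattice cycle in the tree model. Every nonempty connected subset of a polymer is a polymer. The intrinsic diameter of $A$ is the diameter of the graph of cells restricted to $A$. Put $\alpha_n=a_n\lambda^{-n}$.

### 3.1 Counting estimates

Part (a) below is a case of Madras's bound [14]. Part (c) is due to Janse van Rensburg [9] for trees. We include proofs that cover all three models.

**Lemma 3.**

*(a) $\alpha_n\le Cn^{-1/2}$.*

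*(b) The limit $\lambda_L$ exists, and $\lambda_L^{\,n+1}\ge a_n(L)/2$ for all $n\ge1$.*

*(c) $\alpha_n\ge\exp(-C\log^2n)$ for $n\ge2$.*

*Proof.* Suppose that $A$ and $B$ share a site. Slide $B$ in a coordinate direction until the $\ell^1$-distance between the two site sets first equals $1$, or $2$ for site animals. Then add one cell linking them. This *join* is a polymer, and deleting the new cell leaves exactly two components: $A$ and the translate of $B$.

If $|A|=|B|$, the join determines the new cell. Indeed, a connected graph has at most one vertex whose deletion leaves exactly two components of equal size.

(a) A polymer $A$ of size $n$ has at least $n/d$ sites. A site is determined by its projections along the first two coordinate directions. So in one of these directions at least $\sqrt{n/d}$ lattice lines meet the sites of $A$.

For each such line, place the lexicographically first site of $B$ at a site of $A$ on that line, and join in that direction. The join, together with a choice of which half is $A$, determines $A$, $B$ and the line. Thus

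$$a_{2n+1}\ge\tfrac12\sqrt{n/d}\;a_n^2.$$

The numbers $z_n=\frac12\sqrt{n/d}\,a_n$ therefore satisfy $z_{2n+1}\ge z_n^2$. Iterating gives $z_n\le\lambda^{n+1}$.

(b) Identify the lexicographically first sites of $A$ and $B$, and join in the $x_2$ direction. If each meets at most $L$ layers, so does the join. For $1\le L\le\infty$ this gives

$$a_{n+m+1}(L)\ge\frac{a_n(L)\,a_m(L)}{2(n+m+1)},\qquad a_{2n+1}(L)\ge\tfrac12a_n(L)^2.\tag{6}$$

With $a_0(L)=1$, the first inequality also holds when $n$ or $m$ is zero, by adding one cell in the $x_2$ direction.

The de Bruijn–Erdős lemma [3] says that $y_n/n$ has a limit whenever $y_{n+m}\le y_n+y_m+C\log(n+m)$. Applied to $y_n=-\log a_{n-1}(L)$, it shows that $\lambda_L$ exists. Iterating the second inequality in (6) gives the stated bound.

(c) Fix $s\ge1$, and take a rooted spanning tree of a polymer of size $N$. Repeatedly remove a minimal subtree of descendants having at least $s$ vertices. This produces $k\ge N/(\Delta s)$ pieces of size at most $\Delta s$. All of them, except possibly the root piece, have size at least $s$.

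The polymer is determined by a plane tree on $k$ nodes, the pieces up to translation, and, for each cut, a cell in each of the two pieces together with their relative position. Hence, with $C_s$ depending on $s$,

$$\alpha_N\le C_s\sum_{k\ge N/(\Delta s)}\Big(4\Delta^3s^2\sum_{j=s}^{\Delta s}\alpha_j\Big)^{k-1}.$$

Since $\alpha_N^{1/N}\to1$, the expression in parentheses is at least $1$. So some $j\in[s,\Delta s]$ has $\alpha_j\ge cs^{-3}$.

For large $n$ take $s=\lfloor n/(2\Delta)\rfloor$. Then (6) gives $\alpha_n\ge cn^{-4}\alpha_{n-j-1}$, where $1\le n-j-1\le(1-\frac1{2\Delta})n$. Iterating $O(\log n)$ times proves (c). ∎

### 3.2 A canonical spanning tree and a random search

Identify cells with their midpoints. Order the edges of the graph of cells lexicographically, first by the smaller endpoint and then by the larger. This order is translation invariant. Let $T(A)$ be the minimal spanning tree of $A$ for this order. It omits exactly those edges that are largest on some cycle.

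If $P\subset A$ is connected in $T(A)$, then

$$T(P)\text{ is the restriction of }T(A)\text{ to }P.\tag{7}$$

To see this, note that an edge within $P$ omitted from $T(A)$ is largest on the cycle it closes in $T(A)$. That cycle lies in $P$, so the edge is also omitted from $T(P)$.

For an oriented edge $(u,v)$ of $T(P)$, let $B(u,v)$ be the component containing $v$ after that edge is deleted. Let $H(u,v)$ be the largest number of vertices on a path in $B(u,v)$ starting at $v$.

Given an integer $w$ and a polymer $P$ with $|P|\ge2$, run the following search.

1. Start at a uniformly chosen oriented edge of $T(P)$.
2. At $(u,v)$, either stop, with weight $1$, or move to an oriented edge $(v,z)$ with $z\ne u$, with weight $\big((H(v,z)-w)^+\big)^2$. Choose with probability proportional to weight, and repeat until stopping.
3. On stopping at $(u,v)$, output a uniformly chosen cell of $B(u,v)$.

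Let $q_P$ be the law of the output. It is a probability measure on $P$ that depends only on $P$ and $w$, and it commutes with translations.

### 3.3 Cutting a long polymer

Let $n$ be large and put $\rho=\exp((\log\log n)^2/40)$. Suppose that $|A|=n$ and that $T=T(A)$ has diameter at least $n/\rho$. This includes every polymer whose intrinsic diameter is at least $n/\rho$. Apart from the random cuts, all choices below are fixed once for each translation class.

**The scale.** Root $T$ at an end of a longest path. Let $h(v)$ be the largest number of vertices on a downward path starting at $v$, and put

$$N(r)=\#\{v:h(v)>r\}.$$

Define

$$w_0=\big\lceil e^{\sqrt{\log n}}\big\rceil,\qquad w_{j+1}=w_j^{200},\qquad J=\big\lfloor\tfrac1{16}\log\log n\big\rfloor.$$

Then $200^J\le(\log n)^{1/3}$, so $w_J=n^{o(1)}$. Consequently

$$n\ge N(w_0)\ge\dots\ge N(w_J)\ge n/(2\rho).$$

Since $(\log n)^{J/2}>2\rho$, there is $j<J$ such that $w=w_j$ and $t=w_{j+1}$ satisfy

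$$N(w)\le N(t)\log w.\tag{8}$$

Put $s=w^{100}$, so that $t=s^2$. Both $\rho$ and $\log n$ are $w^{o(1)}$, uniformly in $j$.

**Spines.** The set $S=\{v:h(v)>t\}$ is a subtree containing the root. Let $m$ be the number of its vertices with no child in $S$. Their subtrees of descendants in $T$ are disjoint and have more than $t$ vertices each, so $m\le n/t$. Partition $S$ into $m$ downward paths, called *spines*.

Call the components of $T\setminus S$ *side trees*. For $v\in S$, let $M(v)$ be one plus the total size of the side trees attached at $v$. Let

$$Q(v)=1+\sum_z(h(z)-w)^+,$$

where $z$ runs over the roots of those side trees. A side tree with root $z$ contains at least $(h(z)-w)^+$ vertices with $h>w$. Therefore

$$\sum_{v\in S}M(v)=n,\qquad\sum_{v\in S}Q(v)\le N(w).\tag{9}$$

**Random cuts.** Divide each spine into as many blocks of $3s$ consecutive vertices as possible. The total number $k$ of blocks satisfies

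$$k\ge\frac{N(t)}{3s}-m\ge\frac{N(t)}{4s}\ge\frac n{8\rho s},\qquad m\log n=o(k).\tag{10}$$

In each block $v_1,\dots,v_{3s}$, delete the edge $v_iv_{i+1}$, where $i$ is uniform in $\{s+1,\dots,2s\}$, independently for different blocks. Also delete the $m-1$ edges between spines.

There are $s^k$ equally likely outcomes, each with $k+m$ pieces. Call the $2k$ endpoints of the random cuts *marks*. A piece contains at most two marks. Write $P(x)$ for the piece containing the mark $x$.

The next lemma says that the marks are much easier to find than their number of possible positions would suggest.

**Lemma 4.** *For large $n$,*

$$\sum_{\text{outcomes}}\ \prod_{\text{marks }x}q_{P(x)}(x)\ \ge\ s^kw^{-32k}.$$

*Proof.* Fix a mark $x$ and write $P=P(x)$. Let $x=x_1,x_2,\dots,x_s$ be the consecutive vertices of its block, moving away from the cut. By (7), the branch $B(x_{i+1},x_i)$ of $T(P)$ consists of $x_1,\dots,x_i$ and their side trees. Put $Y=\sum_{i=1}^{w+1}M(x_i)$. We bound the probability that the search follows the spine to $x$.

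- The search starts at some $(x_{i+1},x_i)$ with $w+1\le i<s$ with probability at least $s/(4|P|)$.
- At $(x_{i+1},x_i)$ with $i\ge w+2$, the move towards $x$ has weight at least $(i-1-w)^2$. All other options together have weight at most $Q(x_i)^2$.
- At $(x_{w+2},x_{w+1})$ the branch has $Y$ vertices, so the total weight is at most $1+(Y-1)^2\le Y^2$. The search stops there and outputs $x$ with probability at least $Y^{-3}$.

Hence

$$-\log q_P(x)\le\log\frac{4|P|}s+3\log Y+\sum_{i=w+2}^{s}\log\Big(1+\frac{Q(x_i)^2}{(i-1-w)^2}\Big).\tag{11}$$

We sum (11) over the $2k$ marks and take expectations, one term at a time.

*First term.* We have $\sum_x|P(x)|\le2n$. By concavity and (10), the contribution is at most $2k\log(32\rho)=o(k\log w)$.

*Second term.* Fix a block, a side of its cut, and an index $i$. A given vertex of the block equals $x_i$ with probability at most $1/s$. By (9), the expected sum of $Y$ over all marks is at most $2(w+1)n/s$. By concavity and (10), the contribution is at most

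$$6k\log\big(8\rho(w+1)\big)=(6+o(1))\,k\log w.$$

*Third term.* For any $Q>0$,

$$\sum_{i\ge1}\log(1+Q^2/i^2)\le\int_0^\infty\log(1+Q^2/u^2)\,du=\pi Q.$$

Use the same bound $1/s$, followed by (9), (8) and (10). The contribution is at most

$$\frac{2\pi}s\sum_{v\in S}Q(v)\le\frac{2\pi}sN(t)\log w\le8\pi k\log w.$$

Since $6+8\pi<32$, the expectation of $-\sum_x\log q_{P(x)}(x)$ is at most $32k\log w$. Jensen's inequality finishes the proof. ∎

### 3.4 Summing over polymers

Fix $(j,k,m)$, and let $\mathcal E$ be the set of translation classes with these parameters. A polymer in $\mathcal E$, together with an outcome of its cuts, is determined by the following data.

1. The number of blocks on each spine. There are at most $(n+1)^m$ choices.
2. The $k+m$ pieces up to translation, listed spine by spine from top to bottom.
3. The position of each mark in its piece.
4. The relative position of the two marks at each cut. There are at most $\Delta^k$ choices.
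5. The two cells of each edge between spines, and their relative position. There are at most $(\Delta n^2)^m$ choices.

By (10),

$$\lambda^{-n}\le e^{8k}\prod_{\text{pieces }P}\lambda^{-|P|}e^{-|P|/(\rho s)}.$$

Multiply the inequality of Lemma 4 by $\lambda^{-n}$ and sum over $\mathcal E$. Bound the result by the sum over all possible data. The sum over item 3 contributes at most $1$, because each $q_P$ is a probability measure. We obtain

$$|\mathcal E|\,\lambda^{-n}s^kw^{-32k}\le(2\Delta n^3)^m(e^8\Delta)^k\,\Theta^{k+m},\qquad\Theta=\sum_{i\ge1}\alpha_ie^{-i/(\rho s)}.$$

Lemma 3(a) gives $\Theta\le C\sqrt{\rho s}\le n$. Since $m\log n=o(k)$ and $\sqrt s=w^{50}$,

$$|\mathcal E|\,\lambda^{-n}\le\big(C\sqrt\rho\,w^{-18}\big)^k\le e^{-k}\le\exp\Big(-\frac n{8\rho\,w_J}\Big).$$

Sum over the at most $n^3$ values of $(j,k,m)$, and divide by $\alpha_n\ge\exp(-C\log^2n)$. As $\rho w_J=n^{o(1)}$, this proves Theorem D. ∎

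## 4. Confinement and adsorption

### Proof of Theorem B for branched polymers

Fix $M\ge1$ and take $n=\lceil L(\log L)^{M+2}\rceil$. For large $L$, Theorem D shows that at least half of the polymers of size $n$ have intrinsic diameter at most $L-2$. These meet at most $L$ layers, so $a_n(L)\ge a_n/2$. By Lemma 3(b) and (c),

$$\log\frac\lambda{\lambda_L}\le\frac{\log(4\lambda/\alpha_n)}{n+1}\le\frac{C\log^2n}n=O\Big(\frac1{L(\log L)^M}\Big).\qquad∎$$

### Proof of Theorem B for walks

The argument of [15] concatenates bridges of one fixed length and loses a polynomial factor for each of them. We allow the length to vary, and lose only a power of a logarithm.

An $n$-step *bridge* is a self-avoiding walk with

$$x_2(\gamma_0)<x_2(\gamma_i)\le x_2(\gamma_n)\qquad(1\le i\le n).$$

The walk with no steps counts as a bridge. A concatenation of bridges is a bridge. A time $m$ is a *break time* of a bridge if $\gamma[0,m]$ and $\gamma[m,n]$ are both bridges.

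Let $u(t)$ be the weight of all bridges with at most $t$ steps. Kesten [11] proved that $u(t)\to\infty$; see also [16, Corollary 3.1.8].

Let $\mathcal F_t$ be the set of bridges with length in $(t,2t]$ and no break time in $(t,|\gamma|)$. Let $p_t$ be its weight. Cutting a bridge at its first break time after $t$ gives

$$u(2t)\le(1+p_t)\,u(t).$$

Therefore $\sum_jp_{2^j}=\infty$. In particular,

$$p_t\ge(\log t)^{-2}\quad\text{for infinitely many }t.$$

Fix a large such $t$, and put $r=2t/(\log t)^{1/6000}$. By Theorem C, the members of $\mathcal F_t$ that leave $\{|x_1|<r\}$ have weight at most $te^{-\sqrt t}\le p_t/2$. Discard them.

The remaining family is symmetric under $x_1\mapsto-x_1$. So its members ending in $\{x_1\ge0\}$ have weight at least $p:=(2\log t)^{-2}$, and so do its members ending in $\{x_1\le0\}$.

Concatenate $k$ members of this family. Choose the next one with nonpositive $x_1$-displacement if the current endpoint has $x_1\ge0$, and with nonnegative displacement otherwise. All the endpoints stay in $\{|x_1|<r\}$. The whole walk therefore stays in $\{|x_1|<2r\}$, and meets at most $L=\lceil4r\rceil+1$ layers.

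The concatenation determines its factors: the first factor ends at the first break time after $t$, and so on. The resulting walks thus have total weight at least $p^k$, and their lengths lie in $(kt,2kt]$. Some $n$ in this range has

$$a_n(L)\,\mu^{-n}\ge p^k/(kt).$$

Letting $k\to\infty$ gives $\log(\lambda/\lambda_L)\le t^{-1}\log(1/p)$. Hence

$$L\log\frac\lambda{\lambda_L}\le\frac{C\log\log t}{(\log t)^{1/6000}},$$

which tends to zero along our sequence of values of $t$. ∎

### Proof of Theorem A

Let $\beta>0$. We claim that for every $L$,

$$F(\beta)\ge\log\lambda_L+\frac\beta{dL}.\tag{12}$$

A polymer counted by $a_n(L)$ has at least $n/d$ sites. So some layer contains at least $n/(dL)$ of them.

In a branched model, translate a site of that layer to the origin. This gives $Z_n(\beta)\ge a_n(L)e^{\beta n/(dL)}$, and (12) follows.

For walks, cut at the first visit to that layer and translate the second part to start at the origin. This gives

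$$a_n(L)\,e^{\beta n/(dL)}\le\sum_{m=0}^nc_mZ_{n-m}(\beta)\le\sum_{m=0}^nZ_m(\beta)Z_{n-m}(\beta).$$

The right side is $e^{nF(\beta)+o(n)}$, because $n^{-1}\log Z_n(\beta)$ converges [5]. Again (12) follows.

By Theorem B there is an $L$ with $L\log(\lambda/\lambda_L)<\beta/d$. For this $L$, (12) gives $F(\beta)>\log\lambda$. ∎

By convexity of $\log Z_n$, the expected number of sites in the surface is at least $\beta^{-1}\log\big(Z_n(\beta)/Z_n(0)\big)$. So for every $\beta>0$, the expected fraction of the polymer lying in the surface stays bounded away from zero as $n\to\infty$.
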